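\documentclass[aps,prl,amsmath,amssymb,onecolumn]{revtex4-2}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\para}[1]{\medskip\noindent\textit{\textbf{#1---}}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\veff}{v^{\rm eff}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Hydrodynamic Limit of the Korteweg--de Vries Equation at Arbitrary Soliton Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The kinetic equation of soliton gases is usually obtained from a collision-rate ansatz or from a formal limit of modulation theory. We derive it from the Korteweg--de Vries (KdV) equation itself. For families of smooth solutions whose mean square is bounded on the hydrodynamic scale, radiation included, we prove that the coarse-grained density of states of the Lax operator at time zero determines it at all times. For multisoliton fields of bounded amplitude the limit solves El's kinetic equation, whatever the density, the phases and the spacing of the eigenvalues. Condensates are covered, and neither randomness nor local equilibrium is assumed. The proof extends the exact charge, current and velocity fields of solitons to complex spectral parameters. The transfer matrix between two space--time points is an entire function, so its growth rate is subharmonic, and this constraint yields both the effective velocity and uniqueness. We also find the exponential profile of a nonresonant soliton in the gas and show that, when localized, it follows a characteristic of the kinetic equation.
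\end{abstract}

\maketitle

When solitons of an integrable wave equation collide, they emerge with their shapes intact and their positions shifted \cite{ZK,GGKM}. Zakharov turned this observation into a kinetic theory for dilute ensembles of Korteweg--de Vries (KdV) solitons \cite{Zakharov}. El extended it to finite density through a formal thermodynamic limit of finite-gap modulation theory \cite{El,EK}. El's equation is now recognized as the Euler equation of generalized hydrodynamics (GHD) for KdV \cite{GHD,BDE}, and it underlies the analysis of soliton gases in simulations and experiments \cite{Suret}. To our knowledge, however, its central ingredient, an integral equation for the effective velocity, has not been deduced from the wave dynamics of a general gas.

Two recent works supply microscopic variables for such a deduction. Bonnemain, Copie, Suret and Randoux \cite{BCSR} attach exact charge, current and velocity fields to each soliton and, following Ref.~\cite{Fache}, build an empirical density of states (DOS) from squared eigenfunctions. Doyon \cite{Doyon} defines soliton positions that obey the collision rule exactly and that, under conditions on the density and the spectrum, reproduce the local conserved densities. Both works leave the kinetic equation open.

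Hydrodynamic limits have been proved for hard rods \cite{BDS} and for the box-ball system \cite{CS}. Aggarwal and Nicoletti \cite{AN} recently proved one for the Toda lattice, with independent random initial variables at sufficiently small density. For KdV, rigorous large-scale results concern particular condensates \cite{GGJM} and slowly varying data. For the latter, the weak zero-dispersion limit of Lax, Levermore and Venakides \cite{LL,Venakides} has just been extended to all $L^2$ profiles \cite{KP}.

In this Letter we prove the hydrodynamic limit of KdV for deterministic data with arbitrary microscopic structure. The empirical DOS and flux of Ref.~\cite{BCSR} converge at all times, and for soliton gases of any density the limit obeys El's equation. The argument does not follow individual solitons, so it needs no localization of eigenfunctions. Localization and trajectories are obtained afterwards, as consequences. The main text presents the mechanism and the results, and the proofs are completed in End Matter.

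\para{IST formalism and setting}
The inverse scattering transform (IST) views $u_t+6uu_x+u_{xxx}=0$ as the compatibility condition of
\begin{equation}\label{Lax}
\psi_{xx}+(u+\lambda)\psi=0,\qquad \psi_t=u_x\psi+(4\lambda-2u)\psi_x .
\end{equation}
A multisoliton field is $u=4\sum_m\eta_mQ_m$, where $Q_m=\psi_m^2$ and $\psi_m$ is the normalized bound state at $\lambda_m=-\eta_m^2$ \cite{GGKM}. Each charge satisfies $\partial_tQ_m+\partial_xJ_m=0$. The current and velocity fields of Ref.~\cite{BCSR} can be written as
\begin{equation}\label{Jm}
J_m=(12\eta_m^2-6u)Q_m-2\partial_x^2Q_m,\qquad
v_m=J_m/Q_m=8\eta_m^2-2u-4(\partial_x\log|\psi_m|)^2 .
\end{equation}
To include radiation, let $g(x,t;\lambda)$ be the diagonal of the kernel of $(-\partial_x^2-u-\lambda)^{-1}$. Define the local DOS $\tilde\rho\ge0$ and its flux $\tilde f$, both measures in the energy $E$, by
\begin{equation}\label{DOS}
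g=\int\frac{\tilde\rho(\dd E;x,t)}{E-\lambda},\qquad
\tilde f=-(12E+6u)\tilde\rho-2\partial_x^2\tilde\rho .
\end{equation}
Their bound-state parts are the empirical measures $\sum_mQ_m\delta_{\lambda_m}$ and $\sum_mJ_m\delta_{\lambda_m}$.

We write $\lambda=-k^2$ with $\re k>0$, and $y=\im\lambda$. For a multisoliton field, $2kg$ is an even rational function of $k$ that tends to $1$ at infinity. Its residues fix it to be
\begin{equation}\label{gsol}
2kg=1+\sum_m\frac{2\eta_mQ_m}{k^2-\eta_m^2}.
\end{equation}
Since $\im g\ge0$ just above the positive $\lambda$ axis, letting $\lambda\to0$ gives $\sum_m2Q_m/\eta_m\le1$. We recover the known bound $0\le u\le2\eta_*^2$ whenever all $\eta_m\le\eta_*$.

Consider now smooth real solutions $u=u_\ep$ indexed by a sequence $\ep\to0$, $\ep\le1$. Each is bounded, together with its $x$ derivatives, on bounded time intervals; these bounds may depend on $\ep$. The macroscopic coordinates are $P=(X,T)=(\ep x,\ep t)$, and a microscopic field ``at $P$'' is evaluated at $(X/\ep,T/\ep)$. Our only uniform assumption is
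\begin{equation}\label{H}
\langle u^2\rangle\le C_0,\qquad\text{where}\quad
\langle F\rangle:=\sup_{x,t}\ \ep\int_x^{x+1/\ep}F(x',t)\,\dd x' .
\end{equation}
It holds for all multisoliton fields with $\eta_m\le\eta_*$, regardless of the number of solitons and of their norming constants. By conservation of $\int u^2$, it also holds for Schwartz data with $\ep\int u^2\le C_0$, and for data of period $1/\ep$ with mean square at most $C_0$.

\para{Charge and current at complex spectral parameter}
For nonreal $\lambda$, let $\Psi$ solve both equations \eqref{Lax}, with $\Psi(0,0)=1$ and $\Psi(\cdot,0)$ square integrable at $+\infty$. At fixed $x$, the pair $(\Psi,\Psi_x)$ evolves by a linear system with bounded coefficients. Hence $\Psi$ is square integrable at $+\infty$ at all times, and the charge to the right of $x$ is
\begin{equation}
R(x,t)=\int_x^\infty|\Psi|^2\,\dd x'=\frac{\im(\bar\Psi\Psi_x)}{y}.
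\end{equation}
Thus $\Psi$ never vanishes, and the Weyl function $w=\Psi_x/\Psi$ has an imaginary part $b=\im w$ with the sign of $y$. Differentiating with Eq.~\eqref{Lax} gives $R_x=-|\Psi|^2$ and $R_t=v|\Psi|^2$, where
\begin{equation}\label{v}
v=-8\re\lambda-2u-4|w|^2 .
\end{equation}
This is the velocity field \eqref{Jm}, extended off the real axis. The function
\begin{equation}\label{Leps}
L_\ep(P;\lambda)=-\frac\ep2\log\frac{R(P)}{R(0)}
\qquad\text{obeys}\qquad
\partial_XL_\ep=q:=\frac{y}{2b}>0,\quad \partial_TL_\ep=-vq ,
\end{equation}
so it is a label carried by the flow of $v$. In ergodic potentials the mean of $q$ is the Lyapunov exponent \cite{JM,Kotani}.

Throughout, $K$ denotes a bound of the form $C(2+|\lambda|+1/|y|)^d$. The constants $C,d\ge1$ are independent of $\ep$ and $\lambda$, and uniform for $P$ in bounded sets. Let $\Psi_-$ be the solution that is square integrable at $-\infty$, and let $w_-=-\partial_x\Psi_-/\Psi_-$. We show in End Matter that Eq.~\eqref{H} implies
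\begin{equation}\label{wbound}
|b|^{\pm1},\ |w|,\ |w_-|\le K/\ep .
\end{equation}
Since $R=|\Psi|^2b/y$, it follows that
\begin{equation}\label{Lpsi}
L_\ep=-\ep\log|\Psi|+O\big(\ep\log(K/\ep)\big).
\end{equation}

\para{A constraint from the transfer matrix}
Let $\mathcal M(P,P';\lambda)$ be the matrix that carries $(\psi,\psi_x)$ from $P'$ to $P$ under Eq.~\eqref{Lax}. It has unit determinant and is entire in $\lambda$. Therefore $h_\ep=\ep\log\|\mathcal M\|$ is nonnegative and subharmonic in the whole $\lambda$ plane. Off the real axis,
\begin{equation}
\mathcal M=\mathcal S(P)\,{\rm diag}\!\left(\frac{\Psi(P)}{\Psi(P')},\frac{\Psi_-(P)}{\Psi_-(P')}\right)\mathcal S(P')^{-1},\qquad
\mathcal S=\begin{pmatrix}1&1\\ w&-w_-\end{pmatrix}.
\end{equation}
The Wronskian $\mathcal W=-\Psi\Psi_-(w+w_-)$ is constant, and $|w+w_-|\ge|b|$. By Eq.~\eqref{wbound}, the two diagonal entries are reciprocal, and $\mathcal S^{\pm1}$ are bounded, up to powers of $K/\ep$. Hence
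\begin{equation}\label{key}
h_\ep(\lambda)=|L_\ep(P;\lambda)-L_\ep(P';\lambda)|+O\big(\ep\log(K/\ep)\big).
\end{equation}

The modulus of every increment of $L_\ep$ is thus asymptotically subharmonic. For displacements in $x$ this is the classical mechanism behind the Thouless formula \cite{Thouless,CraigSimon}. The new point is that, imposed for all space--time displacements, it determines the dynamics.

We call a real function $L(P;\lambda)$, continuous on $\mathbb R^2\times(\mathbb C\setminus\mathbb R)$, \textit{admissible} if it is harmonic in $\lambda$, even under $\lambda\mapsto\bar\lambda$, zero at $P=0$, and has three further properties:
\begin{enumerate}
\item[(A1)] For all $P,P'$, the function $|L(P)-L(P')|$ extends to a subharmonic function on $\mathbb C$ of at most polynomial growth.
\item[(A2)] $L(X,T)-\re(kX-4k^3T)\to0$ as $\lambda\to\infty$ along each nonreal ray.
\item[(A3)] For each nonreal $\lambda$, the map $X\mapsto L(X,0;\lambda)$ is nondecreasing and onto $\mathbb R$.
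\end{enumerate}
Lemma~\ref{ordered} below assigns to such an $L$ a value at every real $\lambda$ as well. We write $\nabla^2$ for the Laplacian in $\lambda$. Weak limits are tested against smooth compactly supported functions.

\begin{theorem}[Hydrodynamic limit]\label{T1}
Assume Eq.~\eqref{H}, and suppose that $\tilde\rho(\dd E;X/\ep,0)\,\dd X$ converges weakly to $\rho_0$. Then $L_\ep$ converges, locally uniformly off the real axis, to the unique admissible $L$ with $\nabla^2\partial_XL(X,0)=2\pi\rho_0$. With $\gamma=\partial_XL$ and $\omega=-\partial_TL$,
\begin{equation}\label{limits}
\tilde\rho\rightharpoonup\rho:=\frac{\nabla^2\gamma}{2\pi}\quad\text{at every }T,\qquad
\tilde f\rightharpoonup f:=\frac{\nabla^2\omega}{2\pi}\quad\text{in space--time}.
\end{equation}
At every $T$, the wave field converges weakly to a function $\bar u$ determined by $\gamma=\re(k-\bar u/2k)+O(|k|^{-3})$ along nonreal rays.
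\end{theorem}

Every sequence satisfying Eq.~\eqref{H} has a subsequence whose initial DOS converges, so the second hypothesis only selects the initial state. Two microscopically different wave fields with the same $\rho_0$ have the same macroscopic future. The theorem applies, realization by realization, to random ensembles that satisfy Eq.~\eqref{H} and whose initial DOS self-averages.

It also applies to $u_\ep(x,0)=u_0(\ep x)$ with $u_0$ Schwartz or smooth and periodic, since then $g\to\frac12(-\lambda-u_0(X))^{-1/2}$ at $T=0$. The weak zero-dispersion limit therefore exists for such profiles of any shape. For decaying profiles this special case is known \cite{KP}.

\para{Kinetic equation and soliton gas theory}
Equation~\eqref{limits} gives $\partial_T\rho+\partial_Xf=0$, and property (A1) closes this conservation law. For an infinitesimal displacement with velocity $c$, it says that $|\omega-c\gamma|$ is subharmonic. The Laplacian of $\omega-c\gamma$ must then have the sign of $\omega-c\gamma$:
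\begin{equation}\label{sign}
(\omega-c\gamma)(f-c\rho)\ge0\qquad\text{for all real }c .
\end{equation}
A quadratic polynomial in $c$ can be nonnegative only if its discriminant is not positive. Here the discriminant is $(\omega\rho-\gamma f)^2$, so it vanishes.

\begin{theorem}[Kinetic equation]\label{T2}
In the setting of Theorem~\ref{T1} the following statements hold.

(a) At every $P$ where $L$ is differentiable as a map into $L^2_{\rm loc}(\mathbb C)$, one has $\gamma f=\omega\rho$ as measures on the real axis.

(b) If $|u_\ep|\le U$ uniformly, almost every $P$ is such a point. There $f=\veff\rho$ with $|\veff+12E|\le6U$, and
\begin{equation}\label{kinetic}
\partial_T\rho+\partial_X(\veff\rho)=0,\qquad \veff\gamma=\omega\quad\rho\text{-almost everywhere}.
\end{equation}

(c) For multisoliton fields with $\eta_m\le\eta_*$, Theorem~\ref{T1} only requires the weak convergence of $\sum_mQ_m\delta_{\eta_m}$ on $\eta>0$ at $T=0$. Write $\rho,f$ for the limiting measures in the variable $\eta>0$, and let $G(k,\mu)=\log|(k+\mu)/(k-\mu)|$. Then $\bar u=4\int\eta\,\rho(\dd\eta)$ and
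\begin{equation}\label{Thouless}
\gamma=\re k-\int G(k,\mu)\rho(\dd\mu)\ge0,\qquad
\omega=4\re k^3-\int G(k,\mu)f(\dd\mu).
\end{equation}
Consequently, for almost every $P$ and $\rho$-almost every $\eta$,
\begin{equation}\label{Eleq}
\veff(\eta)=4\eta^2+\frac1\eta\int\log\left|\frac{\eta+\mu}{\eta-\mu}\right|\big[\veff(\eta)-\veff(\mu)\big]\rho(\dd\mu).
\end{equation}

(d) In case (c), the limit coincides with any classical solution of El's equation with the same initial DOS. Here classical means that $\rho$, $\veff$ and their first $X$ and $T$ derivatives are bounded and continuous on $(0,\eta_*]\times\mathbb R\times[0,T_1]$, and that the continuity equation and Eq.~\eqref{Eleq} hold there pointwise.
\end{theorem}

Equation~\eqref{Eleq} is the collision-rate ansatz, now a theorem. The inequality in Eq.~\eqref{Thouless} bounds the density of the gas, and it is saturated by condensates \cite{Congy}. There Eq.~\eqref{kinetic} reduces to $\gamma=\omega=0$, while (A1) still selects a unique evolution, also after wave breaking.

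The function $L$ plays the role of the coordinate that linearizes GHD \cite{DSY,HD}. The ratio $\omega/\gamma$ extends the known expression for the speed of a soliton on a finite-gap background \cite{KT}.

\para{Localization and trajectories of individual solitons}
In case (c), select one soliton $m=m(\ep)$ with $\eta_m\to\eta>0$. We call it \textit{nonresonant} if
\begin{equation}\label{NR}
\lim_{\delta\to0}\ \limsup_{\ep\to0}\ \ep\sum_{n:\ 0<|\lambda_n-\lambda_m|<\delta}\log\frac1{|\lambda_n-\lambda_m|}=0 .
\end{equation}
This excludes tunneling between nearly degenerate states. It holds, for instance, if the eigenvalue spacings near $\lambda_m$ are bounded below by a multiple of $\ep$.

\begin{theorem}[Tracers]\label{T3}
Let soliton $m$ be nonresonant, and suppose that $\ep\log Q_m(X_\ep/\ep,0)\to0$ for some $X_\ep\to X_0$. Then, locally uniformly in $(X,T)$,
\begin{equation}\label{profile}
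\ep\log\big[\psi_m^2+(\partial_x\psi_m)^2\big]\to-2\,\big|L(X,T;-\eta^2)-L(X_0,0;-\eta^2)\big| .
\end{equation}
Suppose in addition that $Q_m\,\dd x$ concentrates at $X_0$ when $T=0$, and that $L(\cdot,T;-\eta^2)$ is strictly increasing for each $T$. Then $Q_m\,\dd x$ concentrates at the unique point $X(T)$ where the right side of Eq.~\eqref{profile} vanishes. The center of mass $\bar x_m=\int xQ_m\,\dd x$ satisfies $\ep[\bar x_m(T/\ep)-\bar x_m(0)]\to X(T)-X_0$.
\end{theorem}

For a classical solution with $\gamma>0$, the level line $X(T)$ is the characteristic $\dot X=\omega/\gamma=\veff(\eta)$. On macroscopic time intervals, this confirms the identification of $\veff$ with the averaged center-of-mass velocity proposed in Ref.~\cite{BCSR}.

Equation~\eqref{profile} also addresses the localization question raised there. The local decay rate of $\psi_m$ is $\gamma=\eta-\int G(\eta,\mu)\rho(\dd\mu)$. It equals $\eta$ in vacuum and vanishes exactly where the condensate bound is saturated. The corresponding relation for the Toda lattice in equilibrium appears in Ref.~\cite{Aggarwal}.

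\para{Discussion}
The Euler-scale dynamics of KdV follows from two properties of the Lax pair: the spectral problem is self-adjoint, and the transfer matrix is entire. No mixing or relaxation enters the argument. This is why it reaches dense gases, condensates, and fields that contain radiation.

The results have limits. They give no rate of convergence and do not describe fluctuations, whereas quantitative trajectory estimates are available for dilute random Toda data \cite{AN}. Under Eq.~\eqref{H} alone the evolution is characterized by (A1)--(A3); the almost-everywhere form \eqref{kinetic} is proved for uniformly bounded fields, which include all the soliton gases of case (c). We expect the method to adapt to the Toda lattice and to the defocusing nonlinear Schr\"odinger equation, but have not shown this. Focusing equations lack self-adjointness and would need a further idea.

\section*{End Matter}

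\para{Bounds on the Weyl functions}
By conjugation it suffices to treat $y>0$. Write $k=\alpha-i\beta$, so that $\alpha,\beta>0$, $y=2\alpha\beta$ and $\alpha^{\pm1},\beta^{\pm1}\le K$. The Riccati equation $w_x=k^2-u-w^2$ gives $b_x=-2b(q+\re w)$. We measure the departure from the vacuum value $w=-k$ by
\begin{equation}\label{sV}
s=\frac{w+k}{b},\qquad V=\frac{|w+k|^2}{b},\qquad\text{so that}\quad q=\frac{\alpha\beta}{b}=\alpha(1-\im s).
\end{equation}
Using $(w+k)_x=-u-(w+k)(w-k)$, we find
\begin{align}
V_x&=2\alpha V+y|s|^2-2u\re s,\label{Vx}\\
2ks&=s_x+u/\beta+\mathcal E,\qquad \mathcal E:=(2\alpha s-u/\beta)\im s-V .\label{sx}
\end{align}
Expanding $|w|^2=|(w+k)-k|^2$ in Eq.~\eqref{v} gives
\[
vq=4\re k^3-2\alpha u(1-\im s)-4\alpha\im(k^2s)-2yV .
\]
When Eq.~\eqref{sx} is inserted in the third term, $u$ drops out:
\begin{equation}\label{flux}
vq=4\re k^3-2\alpha\im(ks_x)-4\alpha^2\im(s)\im(ks)-3yV .
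\end{equation}

For fixed $\ep,\lambda,t$, the function $V$ is bounded in $x$. Indeed, boundedness of $u$ gives $R\ge c(|\Psi|^2+|\Psi_x|^2)$ for some $c>0$, that is, $b\ge cy(1+|w|^2)$. Equation~\eqref{Vx} implies
\[
V_x\ge2\alpha V+\tfrac y2|s|^2-\tfrac2yu^2 .
\]
Integrating to $+\infty$ with the weight $e^{-2\alpha x}$ yields
\begin{equation}\label{Vbound}
V(x)\le\frac2y\int_0^\infty e^{-2\alpha z}u^2(x+z)\,\dd z .
\end{equation}
Integrating instead over a cell of length $1/\ep$, without weight, yields $\frac y2\langle|s|^2\rangle\le\frac2yC_0+\sup\ep V$. Together with Eq.~\eqref{H}, these give
\begin{equation}\label{averages}
\ep V\le\frac{C(1+1/\alpha)}{y},\qquad
\langle V\rangle\le\frac{C}{\alpha y},\qquad
\langle|s|^2\rangle\le\frac{C(1+1/\alpha)}{y^2}.
\end{equation}

From $V\ge(b-\beta)^2/b$ we get $b\le V+2\beta$ and $(1+|w|^2)/b\le K(1+V)$. This proves Eq.~\eqref{wbound}, the case of $w_-$ following by the reflection $x\to-x$. It also gives
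\begin{equation}\label{qbounds}
\langle q^2\rangle+\langle|vq|\rangle+\langle b\rangle\le K .
\end{equation}
If $|u|\le U$, then $V\le K$ by Eq.~\eqref{Vbound}, and $q+|vq|\le K$ pointwise.

\para{Two lemmas on subharmonic functions}
We use standard potential theory \cite{Ransford}. The first lemma removes the singularity of $K$ on the real axis, by an argument of Hardy--Littlewood type \cite{FS}.

\begin{lemma}\label{growth}
If $h\ge0$ is subharmonic in $\mathbb C$ and $h\le C(2+|\lambda|+1/|y|)^d$, then $h\le C'(1+|\lambda|)^d$, where $C'$ depends only on $C$ and $d$.
\end{lemma}

\noindent\textit{Proof.} Let $p=1/(2d)$ and fix $\lambda_0$. Set $S=\sup_{|z|<1}(1-|z|)^{2/p}h(\lambda_0+z)$ and $I=\int_{|z|<1}h(\lambda_0+z)^p$. On the disc of radius $r=(1-|z|)/2$ about $\lambda_0+z$ we have $h\le Sr^{-2/p}$. The mean value inequality then gives
\[
h(\lambda_0+z)\le(\pi r^2)^{-1}(Sr^{-2/p})^{1-p}I .
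\]
Hence $h(\lambda_0)^p\le S^p\le2^{2/p}I/\pi$. Since $|y|^{-1/2}$ is locally integrable, $I$ is at most a constant times $(1+|\lambda_0|)^{1/2}$. \hfill$\square$

\begin{lemma}\label{ordered}
Let $D$ be real, harmonic off the real axis and even under conjugation, and let $|D|$ be subharmonic in $\mathbb C$. Then $D\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$, and
\begin{equation}\label{test}
\int\nabla D\cdot\nabla\zeta\le0
\end{equation}
for every compactly supported $\zeta\in H^1$ with $\zeta\ge0$ and $\zeta=0$ almost everywhere on $\{D\le0\}$. The parts $D_\pm=\max(\pm D,0)$ are subharmonic. Thus $\nabla^2D$ is a signed measure on $\mathbb R$, and every real point is a Lebesgue point of $D$. With $D$ defined there by its Lebesgue value, $D\,\nabla^2D\ge0$.
\end{lemma}

\noindent\textit{Proof.} A nonnegative subharmonic function is locally bounded, and it lies in $H^1_{\rm loc}$ by Caccioppoli's inequality. Off the axis, $|\nabla D|=|\nabla|D||$ almost everywhere. So $D$ is $H^1$ up to the axis and, being even, across it.

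Since $\nabla\zeta=0$ almost everywhere on $\{\zeta=0\}$, the integral \eqref{test} equals $\int\nabla|D|\cdot\nabla\zeta\le0$.

Now take $\zeta=\varphi\,\theta(D)$, where $\varphi\ge0$ is a test function and $\theta$ is Lipschitz, nondecreasing and zero on $(-\infty,0]$. Drop the nonnegative term containing $\theta'$, and let $\theta$ increase to the indicator of $(0,\infty)$. This gives $\int\nabla D_+\cdot\nabla\varphi\le0$, and the same argument applies to $-D$. A finite subharmonic function is upper semicontinuous and is the limit of its disc averages, so all points are Lebesgue points for it.

Finally, mollifications of $D$ converge everywhere, boundedly, and in $H^1_{\rm loc}$. Therefore
\[
\int\varphi D\,\nabla^2D=-\int\nabla D\cdot\nabla(\varphi D)=-\int\nabla|D|\cdot\nabla(\varphi|D|)\ge0 .\qquad\square
\]

\para{Limit points are admissible}
By Eqs.~\eqref{Leps} and \eqref{qbounds}, $L_\ep$ varies by at most $K\delta^{1/2}$ over an $X$ interval of length $\delta\le1$. Comparing $L_\ep$ with its average over that interval gives
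\[
|L_\ep(X,T)-L_\ep(X,T')|\le2K\delta^{1/2}+K|T-T'|/\delta .
\]
So $L_\ep$ is equicontinuous in $P$, and $|L_\ep|\le K$ on bounded sets. By Eq.~\eqref{Lpsi}, it is asymptotic to a locally bounded family of harmonic functions of $\lambda$. Every subsequence therefore has a further subsequence that converges, locally uniformly off the axis, to a function $L$ harmonic in $\lambda$.

Equation~\eqref{key} gives $h_\ep\le K$. By Lemma~\ref{growth}, $h_\ep\le C'(1+|\lambda|)^d$ on $\mathbb C$, uniformly in $\ep$. Thus $h_\ep\to|L(P)-L(P')|$ in $L^1_{\rm loc}(\mathbb C)$, which proves (A1).

By Jensen's inequality, each cell average of $q=y/2b$ is at least $y/(2\langle b\rangle)\ge1/K$. This proves (A3).

Along a nonreal ray, $\alpha$ and $\beta$ are comparable to $|k|$. Equation~\eqref{averages} then gives
\[
\langle|s|^2\rangle=O(|k|^{-4}),\qquad \langle V\rangle+\langle|\mathcal E|\rangle=O(|k|^{-3}).
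\]
Put $L^\circ=L-\re(kX-4k^3T)$. By Eq.~\eqref{sV}, $\partial_XL^\circ$ is $O(|k|^{-1})$ in $L^2$ of unit intervals, uniformly in $T$. Integrate Eq.~\eqref{flux} against a bump function $\chi(X)$ of unit mass. The term with $s_x$ is $O(\ep)$ after an integration by parts, so $\partial_T\int\chi L^\circ\,\dd X=O(|k|^{-1})$. Since $L^\circ(0)=0$, we conclude that $L^\circ(P)=O(|k|^{-1})$, which proves (A2).

In the same way, Eqs.~\eqref{sV} and \eqref{sx} show that any weak limit $\bar u$ of $u$ at time $T$ satisfies
\begin{equation}\label{ubar}
\partial_XL=\re(k-\bar u/2k)+O(|k|^{-3})
\end{equation}
in the sense of distributions.

\para{Identification of the DOS and of the flux}
Let a dot denote $\partial_\lambda$, and set
\begin{equation}
A=4\lambda-2u,\qquad j=-(12\lambda+6u)g-2g_{xx},\qquad \Theta=\dot\Psi/\Psi-g\dot w .
\end{equation}
We claim that $\Theta_x=g$ and $\Theta_t=-j$. The first identity is of the type used in Ref.~\cite{JM}.

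From $g=\Psi\Psi_-/\mathcal W=-1/(w+w_-)$ and Eq.~\eqref{Lax},
\[
g_x=1+2wg,\quad g_t=Ag_x-A_xg,\quad \dot w_x=-1-2w\dot w,\quad \dot w_t=(4w+A\dot w)_x .
\]
Hence $(g\dot w)_x=\dot w-g$, which gives $\Theta_x=g$. Similarly $(g\dot w)_t=A(\dot w-g)+4gw_x$, while $(\dot\Psi/\Psi)_t=4w+A\dot w$. So $\Theta_t=4w-4gw_x+Ag$. This equals $-j$, because $g_{xx}=2w-2gw_x-4(u+\lambda)g$.

The function $w$ maps the upper half plane into itself, so the Schwarz--Pick lemma gives $|\dot w|\le b/y$. As $|g|\le1/|b|$, we get $|g\dot w|\le1/|y|$. Using $\dot\Psi/\Psi=2\partial_\lambda\log|\Psi|$, it follows that along the chosen subsequence
\begin{equation}\label{Theta}
\ep\Theta\to-2\partial_\lambda L .
\end{equation}

Let $\chi\in C_c^\infty(\mathbb R)$, and let $\tilde\chi\in C_c^\infty(\mathbb C)$ be an extension with $\bar\partial\tilde\chi$ vanishing to infinite order on $\mathbb R$. The Cauchy--Pompeiu formula and Eq.~\eqref{DOS} give
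\[
\int\chi\,\dd\tilde\rho=\frac1\pi\int\bar\partial\tilde\chi\;g,\qquad
\int\chi\,\dd\tilde f=\frac1\pi\int\bar\partial\tilde\chi\;j .
\]
These are respectively $\partial_XN_\ep$ and $-\partial_TN_\ep$, where
\begin{equation}
N_\ep(P):=\frac\ep\pi\int\bar\partial\tilde\chi\;\Theta
=-\frac1{2\pi}\int\nabla^2\tilde\chi\;\ep\log|\Psi|+O(\ep)
\ \longrightarrow\ \frac1{2\pi}\int L(P)\,\nabla^2\tilde\chi .
\end{equation}
The convergence is dominated, since $|\ep\log|\Psi||\le K$. By Lemma~\ref{ordered}, $\nabla^2L(P)$ is a measure on $\mathbb R$. This proves Eq.~\eqref{limits} for every limit point, and shows that the initial DOS converges along a subsequence.

\para{Uniqueness}
Let $L,L'$ be admissible, with the same $\rho_0$. The difference $L(X,0)-L'(X,0)$ is harmonic in $\mathbb C$ and has polynomial growth. It is thus a polynomial, and it vanishes by (A2). Write $\ell_X$ for the common initial value. Fix $P$, and put $B=L(P)$ and $B'=L'(P)$. We show that $(B-B')_+$ is subharmonic by placing initial values between $B'$ and $B$.

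Fix a disc $\mathbb D$ and $\delta>0$. By (A1) and Lemma~\ref{ordered}, the functions
\[
(B-\ell_X)_+,\qquad(\ell_X-B')_+,\qquad|\ell_X-\ell_{X'}|
\]
are subharmonic. By (A3) and continuity, they decrease to zero off the axis as $X\to+\infty$, as $X\to-\infty$, and as $X'\to X$ from either side, respectively. Dominated convergence and the mean value inequality make each convergence uniform on $\mathbb D$. So there are points $X_1<\dots<X_n$ such that $\ell_i=\ell_{X_i}$ satisfy, almost everywhere on $\mathbb D$,
\[
\ell_1\le B'+\delta,\qquad \ell_n\ge B-\delta,\qquad 0\le\ell_{i+1}-\ell_i\le\delta .
\]

Set $a_i=\min\{(B-\ell_i)_+,(\ell_i-B')_+\}$. Wherever $B-B'\ge3\delta$, the first index $i$ with $\ell_i\ge B'+\delta$ has $a_i\ge\delta$. Let $\theta$ rise linearly from $0$ at $3\delta$ to $1$ at $4\delta$, and be constant elsewhere. For a test function $\varphi\ge0$ supported in $\mathbb D$, the function $\zeta=\varphi\,\theta(B-B')$ splits as
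\begin{equation}
\zeta=\sum_i\zeta_i,\qquad \zeta_i=\frac{\zeta\,a_i}{\max(\delta,\sum_la_l)}\in H^1 .
\end{equation}
Each $\zeta_i$ is allowed in Eq.~\eqref{test} both for $D=B-\ell_i$, an increment of $L$, and for $D=\ell_i-B'$, an increment of $L'$. Adding these inequalities over $i$ gives $\int\nabla(B-B')\cdot\nabla\zeta\le0$. Dropping the nonnegative term with $\theta'$ and letting $\delta\to0$, we obtain $\int\nabla(B-B')_+\cdot\nabla\varphi\le0$.

Thus $(B-B')_+$ is subharmonic, is $O(|\lambda|^d)$ for some $d$, and tends to zero along nonreal rays by (A2). Finitely many such rays cut the plane into sectors of opening less than $\pi/d$. By the Phragm\'en--Lindel\"of principle the function is bounded in each sector. A subharmonic function bounded above on $\mathbb C$ is constant, so $(B-B')_+=0$. Exchanging $L$ and $L'$ gives $B=B'$.

All limit points of $L_\ep$ therefore coincide, and Eq.~\eqref{ubar} determines $\bar u$. This completes the proof of Theorem~\ref{T1}.

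\para{Equation of state}
At a point of differentiability, $\omega-c\gamma$ is an $L^2_{\rm loc}$ limit of difference quotients of $L$. By (A1) it satisfies the hypotheses of Lemma~\ref{ordered}, and so does $\gamma$. This proves Eq.~\eqref{sign}. Taking densities with respect to $\rho+|f|$, and $c$ rational, justifies the discriminant argument and proves Theorem~\ref{T2}(a).

If $|u|\le U$, then $|L(P)-L(P')|\le K|P-P'|$. Lemma~\ref{growth} improves this to
\begin{equation}\label{Lip}
|L(P)-L(P')|\le C'(1+|\lambda|)^d|P-P'|\qquad\text{on }\mathbb C .
\end{equation}
Rademacher's theorem for Hilbert-valued maps gives differentiability almost everywhere. In Eq.~\eqref{DOS}, the term $\partial_x^2\tilde\rho=\ep^2\partial_X^2\tilde\rho$ tends weakly to zero. Hence $|f+12E\rho|\le6U\rho$, and (b) follows from (a).

\para{Multisoliton fields}
Equations~\eqref{Jm} and \eqref{gsol}, with $u=4\sum_m\eta_mQ_m$, give
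\begin{equation}\label{jsol}
2kj=12k^2+\sum_m\frac{2\eta_mJ_m}{k^2-\eta_m^2}.
\end{equation}
By Eq.~\eqref{Theta}, $2kg\rightharpoonup2\partial_k\gamma$ and $2kj\rightharpoonup2\partial_k\omega$ for any limit point $L$.

The measures $\sum_m\eta_mQ_m\delta_{\eta_m}$ have mass $u/4\le\eta_*^2/2$. Along a subsequence, at fixed $T$ or in space--time, they converge weakly on $[0,\eta_*]$ to a measure $\sigma$, equal to $\eta\rho$ on $\eta>0$. Integrate Eq.~\eqref{gsol} in $k$, fixing the constant by (A2):
\[
\gamma=\re k-\int\mu^{-1}G(k,\mu)\,\sigma(\dd\mu).
\]
The integrand is nonnegative, and equals $2\re(1/k)$ at $\mu=0$. Since $\gamma\ge0$ for arbitrarily small $k$, the measure $\sigma$ has no atom at $0$. This gives the first formula in Eq.~\eqref{Thouless}, and the formula for $\bar u$. At $T=0$ it shows that the bound-state part of the DOS determines $L(X,0)$.

By Eq.~\eqref{Jm}, the limit of $\sum_m\eta_mJ_m\delta_{\eta_m}$ is bounded by a multiple of $\sigma$. Equation~\eqref{jsol} therefore gives the second formula in Eq.~\eqref{Thouless}. Near $\lambda=-\eta^2$, the potentials of $\rho$ and of the positive and negative parts of $f$ are bounded and superharmonic. They equal their Lebesgue values, so Eq.~\eqref{Thouless} also holds at $k=\eta$. Inserting it in $\veff\gamma=\omega$ yields Eq.~\eqref{Eleq} and proves (c).

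For (d), take a classical solution and define $\gamma,\omega$ by Eq.~\eqref{Thouless}. The continuity equation provides potentials $L'$ and $n$, vanishing at $P=0$, with
\[
\dd L'=\gamma\,\dd X-\omega\,\dd T,\qquad \dd n=\rho\,\dd X-\veff\rho\,\dd T .
\]
By Eq.~\eqref{Eleq}, both $L'(\cdot;-\eta^2)$ and $n(\cdot;\eta)$ are constant along the characteristics of $\veff(\eta)$. Both are nondecreasing in $X$ at $T=0$, where $L'=L$. So the increments $D$ of $L'$ and $\nu$ of $n$ between any two points satisfy $D\nu\ge0$ at each $\eta\in(0,\eta_*]$.

The function $D$ is continuous in $\lambda$ and zero on $[0,\infty)$. Its Laplacian in the half plane $\re k>0$ is $2\pi\nu(\eta)\,\dd\eta$. Thus $|D|$ is subharmonic where $D\ne0$, and it obeys the mean value inequality trivially where $D=0$. This is (A1), and (A2) is immediate from Eq.~\eqref{Thouless}. The uniqueness proof only compares $P$ with the initial line, so $L'=L$ for $0\le T\le T_1$.

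\para{Tracers}
Let $P_\ep\to P$, $P'_\ep=(X_\ep,0)$ and $D=L(P)-L(X_0,0)$. The function
\[
F(\lambda)=\frac{\Psi(P_\ep)\Psi_-(P'_\ep)}{\mathcal W}=g(P'_\ep)\frac{\Psi(P_\ep)}{\Psi(P'_\ep)}
\]
does not depend on the normalization of $\Psi$ and $\Psi_-$. Writing it with Jost solutions shows that it is meromorphic off $[0,\infty)$, with residue $-\psi_n(P_\ep)\psi_n(P'_\ep)$ at each $\lambda_n$.

Off the axis, $\ep\log|F|\to-D$. By Eqs.~\eqref{wbound}, \eqref{Lpsi} and \eqref{key}, $|\ep\log|F||\le h_\ep+C(1+\log K)$, which has a locally integrable bound independent of $\ep$. The convergence therefore holds in $L^1_{\rm loc}$.

Let $\mathbb D$ be the disc of radius $\delta<\min(1,\eta^2)/2$ about $\lambda_m$. The product $F\prod_{\lambda_n\in\mathbb D}(\lambda-\lambda_n)$ is holomorphic in $\mathbb D$, and each factor $\lambda-\lambda_n$ has modulus below one there. The mean value inequality at $\lambda_m$ gives
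\begin{equation}
\ep\log|\psi_m(P_\ep)\psi_m(P'_\ep)|\le\ep\sum_{\lambda_n\in\mathbb D,\ n\ne m}\log\frac1{|\lambda_n-\lambda_m|}+\frac1{\pi\delta^2}\int_{\mathbb D}\ep\log|F| .
\end{equation}
Let $\ep\to0$ and then $\delta\to0$. By Eq.~\eqref{NR} and Lemma~\ref{ordered}, the upper limit of the left side is at most $-D(-\eta^2)$. Exchanging the two points improves this to $-|D(-\eta^2)|$. Since $|\partial_x\psi_m(x)|\le C\max_{[x,x+1]}|\psi_m|$, we obtain the upper bound in Eq.~\eqref{profile}.

For the lower bound, $\|\mathcal M^{-1}\|=\|\mathcal M\|$ gives
\[
\|(\psi_m,\partial_x\psi_m)(P_\ep)\|\ge|\psi_m(P'_\ep)|\,e^{-h_\ep(\lambda_m)/\ep}.
\]
The mean value inequality for $h_\ep$ gives $\limsup h_\ep(\lambda_m)\le|D(-\eta^2)|$. The sequence $P_\ep\to P$ was arbitrary and the limit is continuous by Eq.~\eqref{Lip}, so Eq.~\eqref{profile} holds locally uniformly.

Finally, for a smooth $\chi(X)$ with bounded derivatives, Eq.~\eqref{Jm} gives
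\begin{equation}\label{Ehrenfest}
\frac{\dd}{\dd T}\int\chi\,Q_m\,\dd x=\int\big[(12\eta_m^2-6u)\chi'-2\ep^2\chi'''\big]Q_m\,\dd x .
\end{equation}
Slowly varying cutoffs $\chi$ show that no charge escapes to $|X|=\infty$ in finite time. By Eq.~\eqref{profile}, the charge concentrates on the level set of $L$, which is a single point $X(T)$. Equation~\eqref{Ehrenfest} also shows that $|X(T)-X_0|\le C|T|$.

Write $X=\chi_0(X)+\chi(X)$, where $\chi_0$ is compactly supported and $\chi$ vanishes near the trajectory up to time $T$. The right side of Eq.~\eqref{Ehrenfest} then tends to zero boundedly, while $\int\chi_0Q_m\,\dd x\to X(T)$. This gives the displacement of the center of mass and completes the proof of Theorem~\ref{T3}.

\end{document}
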